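\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\les}{\lesssim}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calR}{{\mathcal R}}
\def\Im{{\rm Im}\,}
\def\Re{{\rm Re}\,}
\def\la{\langle}
\def\ra{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp dispersive decay on the Schwarzschild manifold]{Sharp dispersive decay for the wave evolution on the Schwarzschild manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ solve the wave equation outside a Schwarzschild black hole of mass $M$, with data $(\psi_0,\psi_1)$ supported in $r>r_0>2M$. We prove that
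\[
\sup_{r\ge r_0}|\psi(t)|\le C|t|^{-1}\big(\|\psi_0\|_{B^{5/2}_{1,1}}+\|\psi_1\|_{B^{3/2}_{1,1}}\big).
\]
All angular momenta are allowed and the norms carry no weights. The rate is that of Minkowski space, and exactly half a derivative is lost: at frequency $\lambda$ the $L^1\to L^\infty$ norm of the evolution is comparable to $\lambda^{5/2}/t$ for all large $\lambda$ and $t$. The loss is realized by the Einstein ring. The proof rests on

\noindent (A) a decay estimate for the radial operators that is uniform in the angular momentum and in the spatial scale;

\noindent (B) geometric optics, to leading order only, on a negatively curved surface that unfolds the caustics.
\end{abstract}

\maketitle

\section{Introduction}

\noindent In three space dimensions a free wave with Cauchy data $(\psi_0,\psi_1)$ obeys the dispersive estimate
\begin{equation}\label{eq:free}
\|\psi(t)\|_\infty\les |t|^{-1}\big(\|\psi_0\|_{B^2_{1,1}}+\|\psi_1\|_{B^1_{1,1}}\big).
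\end{equation}
There are no weights on the right, so the data may be placed anywhere. On a curved space geodesics can be trapped and they can refocus, and both effects work against \eqref{eq:free}.

Schlag, Soffer and Staubach \cite{SSS} proved estimates of this kind on warped products with two conical ends, where trapping is always present. They treat one angular momentum at a time, with a constant that depends on it. Their radial operators have potentials with inverse square decay, as do those of a Schwarzschild black hole. Donninger, Schlag and Soffer carried the analysis over to the black hole \cite{DSS1} and summed over the angular momenta \cite{DSS2}. This gave Price's law, that is, local decay at the rate $t^{-3}$, in weighted norms and with a loss of angular derivatives. Other proofs and refinements are due to Tataru \cite{Ta}, Angelopoulos--Aretakis--Gajic \cite{AAG} and Hintz \cite{Hi}. Decay that is uniform in space had been derived from weighted energies by Blue--Sterbenz \cite{BS} and Dafermos--Rodnianski \cite{DR}.

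In these results on black holes the weights tie the data to the vicinity of the hole. Unweighted local energy and Strichartz estimates were obtained by Marzuola--Metcalfe--Tataru--Tohaneanu \cite{MMTT}, but they give no pointwise rate. As far as we know, the analogue of \eqref{eq:free} on the Schwarzschild manifold has not been established with any number of derivatives.

What the weights conceal is gravitational lensing. A wave emitted far from the hole is focused on a half-line behind it, and this caustic reaches infinity. The logarithmic time dispersive estimates of Burq--Guillarmou--Hassell \cite{BGH} allow trapping but assume negative curvature near the trapped set. Focusing can cost derivatives, as Ivanovici--Lebeau \cite{IL} showed for the exterior of a ball in dimensions four and higher. On conic manifolds it can lower the rate of decay itself, see Jia--Zhang \cite{JZ}. We show that on the Schwarzschild manifold the rate survives, and we determine the exact cost in derivatives.

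Identify the exterior of the black hole with $\R_t\times\{p\in\R^3: r=|p|>2M\}$. The wave equation reads
\begin{equation}\label{eq:wave}
\partial_t^2\psi+H\psi=0,\qquad H=-\frac1{r^2}\Big(1-\frac{2M}r\Big)\Big(\partial_r\, r(r-2M)\,\partial_r+\Delta_{S^2}\Big).
\end{equation}
The operator $H$ is self-adjoint and positive with respect to $(1-2M/r)^{-1}dp$. The Besov norms below are the usual inhomogeneous ones of $\R^3$.

\begin{theorem}\label{thm1}
Let $r_0>2M>0$ and let $\psi$ solve \eqref{eq:wave} with $\psi(0)=\psi_0$, $\partial_t\psi(0)=\psi_1$ in $C_c^\infty(\{r>r_0\})$. Then for all $t\neq0$,
\begin{equation}\label{eq:main}
\sup_{r\ge r_0}|\psi(t)|\le \frac{C(M,r_0)}{|t|}\Big(\|\psi_0\|_{B^{5/2}_{1,1}}+\|\psi_1\|_{B^{3/2}_{1,1}}\Big).
\end{equation}
The estimate fails if either of the indices $5/2$, $3/2$ is lowered.
\end{theorem}

This follows from a two-sided bound at fixed frequency. Let $\mathbf 1$ denote the indicator function of $\{r\ge r_0\}$.

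\begin{theorem}\label{thm2}
Let $\beta\in C_c^\infty((0,\infty))$. For all $\lambda>0$ and $t\ne0$,
\begin{equation}\label{eq:dyadic}
\big\|\mathbf 1\, e^{-it\sqrt H}\beta(\sqrt H/\lambda)\,\mathbf 1\big\|_{L^1\to L^\infty}\le C(M,r_0,\beta)\,\frac{\lambda^2(1+M\lambda)^{\frac12}}{|t|}.
\end{equation}
If $\beta\ge0$ and $\beta\not\equiv0$, then the reverse inequality holds, with another positive constant, for all $t\ge t_0$ and $\lambda\ge\lambda_0$. Here $t_0,\lambda_0$ depend only on $M,r_0,\beta$.
\end{theorem}

The factor $(1+M\lambda)^{1/2}$ agrees with the maximal amplification by a point mass that is computed in the thin lens approximation, see \cite[Chapter 7]{SEF}. Thus Theorem~\ref{thm2} says that neither the strong field nor the infinitely many images created by the photon sphere produce a larger order of magnitude. Some restriction such as $r\ge r_0$ is needed in \eqref{eq:main}, since a wave falling into the hole does not decay uniformly in the time $t$. We do not treat foliations that cross the horizon, or rotating black holes.

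The idea of the proof is as follows. Let the source be at radius $r'$ and the observer at radius $r\ge r'$. Light rays move in planes through the center. The optical metric of such a plane has negative curvature, see Gibbons--Werner \cite{GW}, so its universal cover $\Sigma$ has no conjugate points. The Mehler--Dirichlet formulas express the sum over angular momenta through a wave on $\Sigma$, and all caustics arise from this explicit transform. On $\Sigma$ we use the first term of Hadamard's parametrix. Lifting that parametrix to a universal cover goes back to B\'erard \cite{Be}. A different global Hadamard construction for the Schwarzschild metric, in the $(t,r)$ plane, was given by Casals--Nolan \cite{CN}.

The main point is that one term suffices for all times. We split the error according to the distance $B$ at which the rays pass the hole. The piece belonging to $B$ has angular momentum $\les\lambda B$, and angular momentum is conserved. The energy inequality and the Sobolev inequality on the line therefore bound its effect pointwise. The resulting bounds decay geometrically as $B$ moves away from the Einstein radius $\sqrt{Mr'}$, and their sum is $\lambda^2/r$. One-dimensional scattering theory then converts $1/r$ into $(1+M\lambda)^{1/2}/t$.

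\section{The basic reductions}\label{sec:setup}

\noindent By scaling we take $M=1$. Implicit constants may depend on $r_0$, on the support of $\beta$ and on finitely many of its derivatives. We write $a\approx b$ if $a/b$ lies between two positive constants, $\la x\ra=(1+x^2)^{1/2}$, and
\[
\Lambda=(1+\lambda)^{\frac12}.
\]
Introduce $x=r-3+2\log(r-2)\in\R$ and $R(x)=r(1-2/r)^{-1/2}$. Then
\begin{equation}\label{eq:R}
\frac{R_x}R=\frac{r-3}{r^2},\qquad k:=\frac{R_{xx}}R=\frac{2r-3}{r^4}\approx r^{-3}.
\end{equation}
The function $R$ has the nondegenerate minimum $b_c=\sqrt{27}$ at $x=0$. As $x\to-\infty$ one has $r-2\approx e^{x/2}$ and $R\approx e^{-x/4}$, while $R\approx r\approx\la x\ra$ on $r\ge r_0$.

On spherical harmonics of degree $\ell$, the operator $rHr^{-1}$ acts on $L^2(\R,dx)$ as
\[
H_\mu=-\partial_x^2+V_\mu,\qquad V_\mu=R^{-2}\Big(\mu^2-\frac14+\frac2r\Big)>0,\qquad \mu=\ell+\frac12 .
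\]
With $u=1/r$ and $n=\ell(\ell+1)$ one finds
\[
dV_\mu/du=2u\big(n+3(1-n)u-8u^2\big)=2u(u_\mu-u)(8u+n/u_\mu),
\]
where $\frac13<u_\mu\le\frac38$. Hence $V_\mu$ has a single critical point $x_\mu$, located at $r_\mu=1/u_\mu$, and uniformly in $\mu$
\begin{equation}\label{eq:V}
-V_\mu'/V_\mu\approx (r-r_\mu)/r^2 .
\end{equation}

For $\omega>0$ let $f_\pm\sim e^{\pm i\omega x}$, $x\to\pm\infty$, be the Jost solutions of $H_\mu f=\omega^2f$. They exist since $V_\mu\in L^1$. Let $G_\mu(\omega;x,y)$ be the kernel of $(H_\mu-(\omega+i0)^2)^{-1}$, which equals $f_+(x)f_-(y)$ divided by the Wronskian when $x\ge y$. For real $\beta$ put
\[
K^+_\mu(t)=\int e^{-i\omega t}\beta(\omega/\lambda)G_\mu(\omega)\,d\omega,\qquad K_\mu(t)=\frac1{2i}\Big(K_\mu^+(t)-\overline{K_\mu^+(-t)}\Big).
\]
By Stone's formula and the addition theorem, $\frac\pi2H^{-1/2}e^{-it\sqrt H}\beta(\sqrt H/\lambda)$ has the kernel
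\begin{equation}\label{eq:K}
K(t,p,p')=\frac1{4\pi rr'}\sum_{\ell\ge0}(2\ell+1)P_\ell(\cos\theta)K_\mu(t,x,x'),
\end{equation}
where $\theta$ is the angle between $p$ and $p'$. For \eqref{eq:dyadic} it suffices to prove that
\begin{equation}\label{eq:goal}
|K(t,p,p')|\les\lambda\Lambda/t\qquad\text{for }r\ge r'\ge r_0,\quad t\ge1/\lambda .
\end{equation}
Indeed, $K$ is symmetric and negative times follow by conjugation. If $|t|\le1/\lambda$, we absorb $e^{-i(t-1/\lambda)\sqrt H}$ into $\beta$ and take real and imaginary parts.

Now let $\Sigma=\R_x\times\R_\vp$ with the metric $dx^2+R^2d\vp^2$. It is complete and simply connected, and its curvature is $-k<0$. A computation using \eqref{eq:R} gives
\begin{equation}\label{eq:Sigma}
R^{\frac12}(-\Delta_\Sigma+W)R^{-\frac12}=-\partial_x^2+R^{-2}\Big(-\partial_\vp^2-\frac14+\frac2r\Big),\qquad W=-\frac1{4r^4}.
\end{equation}
The Fourier transform $\hat w(\mu)=\int_\R w(\vp)e^{-i\mu\vp}\,d\vp$ turns the right-hand side into $H_\mu$. To return from $\Sigma$ to the sphere, fix an even $\eta\in C_c^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and set
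\[
T_Lw(\theta)=\sum_{\ell\ge0}\eta(\mu/L)(2\ell+1)P_\ell(\cos\theta)\hat w(\mu),\qquad \tilde w(\vp)=\sum_{n\in\Z}(-1)^nw(\vp+2\pi n).
\]

\begin{lemma}\label{lem:mehler}
Let $w$ be an even Schwartz function and $L\ge1$. Then
\begin{equation}\label{eq:M1}
\|T_Lw\|_\infty\les\|\tilde w\|_\infty^{\frac12}\|\tilde w''\|_\infty^{\frac12},\qquad T_Lw(\pi)=-2\pi\big(\eta(i\partial_\vp/L)\tilde w'\big)(\pi).
\end{equation}
If $w$ is supported in $(-\pi,\pi)$, then also
\begin{equation}\label{eq:M2}
\|T_Lw\|_\infty\les\sup_{0<\theta<\pi}\int_\theta^\pi\frac{|w'(\vp)|\,d\vp}{\sqrt{\cos\theta-\cos\vp}} .
\end{equation}
\end{lemma}

\begin{proof}
Poisson summation gives $2\pi\tilde w(\vp)=2\sum_{\ell\ge0}\hat w(\mu)\cos\mu\vp$. Since $P_\ell(-1)=\sin\mu\pi$, the formula for $T_Lw(\pi)$ follows. Smooth, compactly supported semiclassical functions of $\Delta_{S^2}$ are uniformly bounded on $L^\infty(S^2)$, see \cite[Section 2]{BGT}. So it is enough to estimate the sum $Tw$ without the factor $\eta$. The Mehler--Dirichlet formulas \cite[Section 4.8]{Sz},
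\[
P_\ell(\cos\theta)=\frac2\pi\int_\theta^\pi\frac{\sin\mu\vp\,d\vp}{\sqrt{2(\cos\theta-\cos\vp)}}=\frac2\pi\int_0^\theta\frac{\cos\mu\vp\,d\vp}{\sqrt{2(\cos\vp-\cos\theta)}},
\]
yield
\[
Tw(\theta)=-4\int_\theta^\pi\frac{\tilde w'\,d\vp}{\sqrt{2(\cos\theta-\cos\vp)}}=4\int_0^\theta\frac{|\partial_\vp|\tilde w\,d\vp}{\sqrt{2(\cos\vp-\cos\theta)}}.
\]
This proves \eqref{eq:M2}. The first kernel has bounded integral for $\theta\ge\pi/2$, and the second for $\theta\le\pi/2$. Both $\tilde w'$ and
\[
|\partial_\vp|\tilde w(\vp)=\frac1\pi\int_0^\infty\big(2\tilde w(\vp)-\tilde w(\vp+y)-\tilde w(\vp-y)\big)\frac{dy}{y^2}
\]
are bounded by a multiple of $\|\tilde w\|_\infty^{1/2}\|\tilde w''\|_\infty^{1/2}$, which gives \eqref{eq:M1}.
\end{proof}

\section{The scattering theory for fixed angular momentum}\label{sec:scat}

\noindent In this section we mostly drop the index $\mu$ from $V$ and $G$. Let $\omega\approx\lambda$, and let
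\[
\rho\ge C_0(1+\mu/\lambda),\qquad I=[-\rho,\rho],\qquad d\nu=dx|_I+\rho\,\delta_\rho+\rho\,\delta_{-\rho},
\]
with $C_0$ large. Then $\lambda\rho\ge1$ and $V(\pm\rho)\le\omega^2/2$. We write $\|\cdot\|_\nu$ for the norm of $L^2(\nu)$.

\begin{lemma}\label{lem:res}
The operator on $L^2(\nu)$ with kernel $G(\omega)$ has norm $\les\Lambda\rho/\lambda$.
\end{lemma}

\begin{proof}
Let $h\in C_c(\R)$ and $u=G(\omega)h$. Thus $u''+Qu=-h$ with $Q=\omega^2-V$, and $u\sim c_\pm e^{i\omega|x|}$ as $x\to\pm\infty$. Put $X=\omega|c_+|+\omega|c_-|+\|h\|_1$. We claim that
\begin{equation}\label{eq:X}
\lambda^2\|u\|_\nu^2\les\Lambda\rho X^2 .
\end{equation}

We first show, by a monotonicity argument of Sonin type, that
\begin{equation}\label{eq:sonin}
|u'|^2+\max(Q,0)|u|^2\les X^2 .
\end{equation}
The function $\mathcal E=|u'|^2+Q|u|^2$ satisfies
\begin{equation}\label{eq:Eprime}
\mathcal E'=-V'|u|^2-2\Re(h\bar u'),\qquad \mathcal E(\pm\infty)=2\omega^2|c_\pm|^2 .
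\end{equation}
Integrating from $\pm\infty$ towards $x_\mu$ gives $\sqrt{\mathcal E}\les X$ as long as $Q\ge0$. It remains to bound $u'$ on the interval $(a_1,a_2)=\{Q<0\}$. There we treat real and imaginary parts separately. The function $v=u'+\int_{a_1}^xh$ satisfies $v'=|Q|u$. At an interior maximum with $v>\|h\|_1$ we would have $u=0$ and $u'>0$. Then $v$ would increase to the right of that point, which is absurd. Minima are treated in the same way. Hence $|v|\le\max(\|h\|_1,|v(a_1)|,|v(a_2)|)$, and \eqref{eq:sonin} follows.

Next, let $d=(\mu+|Q(x_\mu)|)^{-1/2}$. Within distance $d$ of $x_\mu$ there is an interval of length $\approx d$ on which $|Q|\gtrsim d^{-2}$. Indeed, $|Q'|\approx\mu^2|x-x_\mu|$ there by \eqref{eq:V}. If $|Q(x_\mu)|\gg\mu$, we can take $[x_\mu,x_\mu+d]$. Otherwise we take the first or the last third of $[x_\mu+d/2,x_\mu+d]$. The integral of $Qu$ over this interval is $O(X)$ by the equation, and $u-u(x_\mu)=O(Xd)$ on it. Therefore $|u(x_\mu)|\les Xd$. In particular $|\mathcal E(x_\mu)|\les X^2$, and \eqref{eq:Eprime} gives
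\[
\int|V'||u|^2\,dx\les X^2 .
\]
Moreover $|u|\les X\mu^{-1/2}$ for $|x-x_\mu|\le\mu^{-1/2}$. These two bounds imply
\[
\int_{|x-x_\mu|\le1}|u|^2\,dx\les\mu^{-\frac32}X^2.
\]

We now split $I$ into three parts. Where $V\le\omega^2/2$, and in particular at $\pm\rho$, we have $\lambda|u|\les X$ by \eqref{eq:sonin}. Where $V>\omega^2/2$ and $|x-x_\mu|\ge1$, we have $\lambda^2\les\rho|V'|$ by \eqref{eq:V}. The rest of $I$ is empty unless $\lambda\les\mu$, and then $\lambda^2\mu^{-3/2}\les\Lambda$. This proves \eqref{eq:X}.

Finally, $(\Im\bar uu')'=-\Im(\bar uh)$ gives $\omega(|c_+|^2+|c_-|^2)\le\int|u||h|$. By mollification, this and \eqref{eq:X} remain true when the source is a measure $h\,d\nu$. Since $\nu(I)=4\rho$, we obtain
\[
\lambda^2\|u\|_\nu^2\les\Lambda\rho\big(\lambda\|u\|_\nu\|h\|_\nu+\rho\|h\|_\nu^2\big),
\]
and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:der}
For $j=1,2$ one has $\partial_\omega^jG=GZ_jG$ on $I\times I$, with composition in $L^2(\nu)$, where $\|Z_1\|\les\lambda$ and $\|Z_2\|\les\lambda\Lambda\rho$.
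\end{lemma}

\begin{proof}
Let $n_\pm(\omega)=\pm f_\pm'(\pm\rho)/f_\pm(\pm\rho)$. The function $r(x)$ extends holomorphically to the half-planes $\pm\Re x\ge\rho-1$, with $|r|\approx|x|$ on the right and $|r-2|\approx e^{\Re x/2}$ on the left. On both of them $|V|\les\mu^2/|\Re x|^2\ll\lambda^2$. The Riccati equation for $z=f_+'/f_+-i\omega$ is $z'+2i\omega z=V-z^2$. It is solved by the fixed point of
\[
z(x)=-e^{i\pi/4}\int_0^\infty \exp\big(2i\omega e^{i\pi/4}y\big)\,(V-z^2)(x+e^{i\pi/4}y)\,dy .
\]
For $|\omega|\approx\lambda$ and $|\arg\omega|\le\pi/8$ this map is a contraction on the holomorphic functions with $|z|\le C\mu^2/(\lambda|\Re x|^2)$. For real $\omega$ the fixed point belongs to $f_+$, because it is integrable on $[\rho,\infty)$. The left end is treated in the same way. Cauchy's estimates now give $|\partial_\omega^jn_\pm|\les\lambda^{1-j}$.

Let $N(\omega)$ be multiplication by $\omega^2$ inside $I$ and by $n_\pm/\rho$ at $\pm\rho$. For $y\in I$ the function $u=G(\omega;\cdot,y)$ satisfies
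\[
\int_I(u'v'+Vuv)\,dx-\int N(\omega)uv\,d\nu=v(y)\qquad\forall\,v\in H^1(I).
\]
Hence $G(\omega_1)-G(\omega_2)=G(\omega_1)\big(N(\omega_1)-N(\omega_2)\big)G(\omega_2)$. It follows that $Z_1=N'$ and $Z_2=N''+2N'GN'$. Since $|N'|\les\lambda$ and $|N''|\les1$, Lemma~\ref{lem:res} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:decay}
For $x\in I$ and $t\in\R$,
\[
\|K_\mu^+(t,x,\cdot)\|_{L^2(I)}\les\lambda^{-\frac12}\la t/(\Lambda\rho)\ra^{-2}.
\]
\end{lemma}

\begin{proof}
Put $\|h\|_*=\|(H_\mu+\lambda^2)^{-1/2}h\|_2$. Since $V\ge0$, we have $\|\delta_x\|_*\les\lambda^{-1/2}$. Now $K_\mu^+(t)=m(\sqrt{H_\mu})$ with
\[
m(\xi)=\int\frac{\beta(\omega/\lambda)}{\xi+\omega}\,\frac{e^{-i\omega t}\,d\omega}{\xi-\omega-i0}.
\]
The Fourier transform of the first factor has $L^1$ norm $\les(\xi+\lambda)^{-1}$, and that of the second is bounded. Thus $|m(\xi)|\les(\xi+\lambda)^{-1}$, which gives the bound $\lambda^{-1/2}$ for all $t$.

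To obtain decay we need the estimate
\begin{equation}\label{eq:kato}
\int_{{\rm supp}\,\beta(\cdot/\lambda)}\|G(\omega)h\|_\nu^2\,d\omega\les\Lambda\rho\,\|h\|_*^2
\end{equation}
for $h\in L^2(I)$ and for $h=\delta_x$. Let $\Pi$ be the spectral projection of $\sqrt{H_\mu}/\lambda$ onto a compact neighborhood of ${\rm supp}\,\beta$ in $(0,\infty)$. By the spectral theorem, $\|G(\omega)(1-\Pi)h\|_\infty\les\lambda^{-1/2}\|h\|_*$, which is enough for this part. For $\Pi h$ we use Kato's theorem \cite[Theorem 5.1]{Ka}: if a bounded operator $\Gamma$ satisfies $\|\Gamma 1_{\mathcal J}(H_\mu)\|^2\le a|\mathcal J|$ for all intervals $\mathcal J$, then
\[
\int_\R\|\Gamma(H_\mu-z-i0)^{-1}g\|^2\,dz\les a\|g\|_2^2 .
\]
We take for $\Gamma$ the projection $\Pi$ followed by restriction to $L^2(\nu)$. Stone's formula and Lemma~\ref{lem:res} give $a\les\Lambda\rho/\lambda$. As $dz=2\omega\,d\omega$ and $\|\Pi h\|_2\les\lambda\|h\|_*$, we get \eqref{eq:kato}.

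Now integrate by parts twice in the definition of $K_\mu^+(t)h$, where $\|h\|_{L^2(I)}=1$. If both derivatives fall on $\beta$, the first part of the proof gives $t^{-2}\lambda^{-5/2}\le t^{-2}\rho^2\lambda^{-1/2}$. By Lemma~\ref{lem:der} and \eqref{eq:kato}, the other terms are bounded at the point $x$ by
\[
t^{-2}\lambda\Lambda\rho\int\|G\delta_x\|_\nu\|Gh\|_\nu\,d\omega\les t^{-2}\lambda(\Lambda\rho)^2\|\delta_x\|_*\|h\|_*\les t^{-2}(\Lambda\rho)^2\lambda^{-\frac12}.\qedhere
\]
\end{proof}

This already takes care of the large angular momenta and of the smallest frequencies.

\begin{corollary}\label{cor:high}
Let $r\ge r'\ge r_0$ and $L=C_1\lambda r'$ with $C_1$ large. Then
\[
\sum_{\mu\ge L}\mu|K_\mu(t,x,x')|\les\lambda r'\min(1,\Lambda r/|t|).
\]
If $\lambda r'\les1$, the same bound holds for the sum over all $\mu$, so that \eqref{eq:goal} is true in that case.
\end{corollary}

\begin{proof}
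Take $\rho=C(r+\mu/\lambda)$ with $C$ large, and let $|y_1|,|y|\le\rho/2$. The function $u=K_\mu(t,y_1,\cdot)$ satisfies $H_\mu u=-\partial_t^2u$, so Lemma~\ref{lem:decay} applies to both $u$ and $\lambda^{-2}H_\mu u$. Since $|u|''\ge-|H_\mu u|$ in the sense of distributions,
\[
|u(y)|\les\lambda\int_{y-1/\lambda}^{y+1/\lambda}\big(|u|+\lambda^{-2}|H_\mu u|\big)\les\la t/(\Lambda\rho)\ra^{-2}.
\]
Thus $U(y):=\sup_t\la t/(\Lambda\rho)\ra^2|K_\mu(t,y_1,y)|\les1$. On functions of $t$ with frequencies $O(\lambda)$, the operator $\partial_t^2$ has norm $O(\lambda^2)$ in this weighted supremum norm. Taking second differences in $y$ and using $\partial_y^2u=Vu+\partial_t^2u$, we find that
\begin{equation}\label{eq:sub}
U''\ge(V_\mu-C\lambda^2)U
\end{equation}
in the sense of distributions.

Suppose $\lambda\le1$. The function $z_0=r\big(1-\log(1-2/r)\big)$, regarded as a function of the tortoise variable $y$, solves $H_{1/2}z_0=0$ and satisfies $z_0\approx\la y\ra$. For small $c$ put $z=\lambda z_0-c\lambda^2z_0^2$. On $|y|\le1/\lambda$ we have
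\[
z\approx\lambda\la y\ra,\qquad H_\mu z\ge H_{1/2}z=c\lambda^2\big(2(z_0')^2+V_{1/2}z_0^2\big)\gtrsim\lambda^2 .
\]
By \eqref{eq:sub} and the maximum principle, $U(y)\les\min(1,\lambda\la y\ra)$. For $\lambda\ge1$ this is trivial. Repeating the argument in the variable $y_1$ gains the further factor $\min(1,\lambda\la y_1\ra)$.

If $\mu\ge L$ and $\ell\ge1$, then $V_\mu-C\lambda^2\gtrsim(\mu/r')^2$ on $|y-x'|\le r'/2$. The maximum principle on that interval gains a factor $e^{-c\mu}$ at $y=x'$. Since $\rho\min(1,\lambda r)\les\mu r$, we conclude that
\[
|K_\mu(t,x,x')|\les\mu\lambda r'\min(1,\Lambda r/|t|)
\]
for all $\mu$, with an extra factor $e^{-c\mu}$ when $\mu\ge L$.
\end{proof}

\section{The geodesic flow on $\Sigma$}\label{sec:geo}

\noindent Fix the source $(x',0)\in\Sigma$ with $r'\ge r_0$, and put $R_0=R(x')$. Geodesic polar coordinates $(s,\alpha)$ around it are global. We measure $\alpha\in[-\pi,\pi]$ from the direction $\partial_x$, and a dot denotes $\partial_s$. The metric is $ds^2+J^2d\alpha^2$, where
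\[
\ddot J=kJ,\qquad J(0)=0,\quad \dot J(0)=1 .
\]
The impact parameter $b=R_0\sin\alpha$ is constant on each ray, and
\begin{equation}\label{eq:ray}
\dot x^2=1-\frac{b^2}{R^2},\qquad \ddot x=\frac{b^2R_x}{R^3},\qquad\dot\vp=\frac b{R^2}.
\end{equation}
Comparing the orthonormal frames $(\partial_x,R^{-1}\partial_\vp)$ and $(\partial_s,J^{-1}\partial_\alpha)$ gives
\begin{equation}\label{eq:frame}
\partial_\alpha x=-\frac{bJ}R,\qquad \partial_\vp=b\,\partial_s+\frac{R\dot x}J\,\partial_\alpha .
\end{equation}

\subsection{The rays}
Let $h_0$ be smooth and nondecreasing, with $h_0(y)=1$ for $y\le0$ and $h_0(y)=y$ for $y\ge2$. Define
\[
B_\infty=\big(1+r'^2(1+\cos\alpha)\big)^{\frac12},\qquad B=B_\infty\,h_0\big((x'-s)/B_\infty\big).
\]
Then $B\approx B_\infty+(x'-s)_+$ is nonincreasing in $s$, and $1\le B\les r'$.

\begin{lemma}\label{lem:rays}
For a large constant $C_*$, the set of $s\ge0$ with $|x|\le C_*B_\infty$ is an interval $[s_-,s_+]$, possibly with $s_+=\infty$. Its length is $\gtrsim B_\infty$, and $s_-=x'+O(B_\infty)$. In particular $s_+\gtrsim r'$. Put
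\[
\sigma=(s-s_+)_+,\qquad\tau=1+\big|[s_-,s_+]\cap[0,s]\big|/B_\infty ,
\]
and call a point \emph{falling} if $s>s_+$ and $x<0$. Then:

{\rm(i)} $B$ is comparable to the minimum of $r$ on the ray up to the parameter $s$. At falling points $r<r_0$, $B\approx1$ and $x=-\sigma+O(1)$. At all other points $r\approx R\approx B+\sigma$.

{\rm(ii)} $|\vp|\les\tau$ and $|s-x'|\les B\tau+\sigma$.

{\rm(iii)} $\tau\les1$ if $B$ exceeds a suitable constant. For all $N$ and all $B_0\ge1$,
\[
\int_{\{B_\infty\le B_0\}}\sup_s\tau^N\,d\alpha\le C_N B_0/r' .
\]
\end{lemma}

\begin{proof}
Let $r'$ be large. If $|\alpha|\le\pi/2$, the ray moves outward and $B_\infty\approx r'$. Otherwise $B_\infty\approx1+|b|$, and the ray moves inward until $R=|b|$, or forever if $|b|\le b_c$. Hence $\inf r\approx B_\infty$ along the ray. For bounded $r'$ this is trivial.

If $C_*$ is large, then $|b|\le R/2$ in the region $|x|\ge C_*B_\infty$. There the ray does not turn and $\dot x=\pm1+O(b^2/R^2)$, so $x\mp s$ varies by $O(B_\infty)$. This gives the statements on $s_\pm$, as well as (i) and the second half of (ii). The first half follows by integrating $\dot\vp$.

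By \eqref{eq:ray}, $\partial_s^2(R^2)=2R_x^2+2kR^2\dot x^2$, which is $\ge1$ for large $r$. So $s_+-s_-\les B_\infty$ if $B_\infty$ is large. If $B_\infty$ is bounded and $B$ is large enough, then $s\le s_-$ and $\tau=1$. For bounded $B_\infty$ we also have $R^2-b_c^2\approx x^2$ on $[s_-,s_+]$, and hence
\[
s_+-s_-\les\int\frac{|dx|}{\sqrt{R^2-b^2}}\les1+\big|\log\big||b|-b_c\big|\big| .
\]
Every power of the right-hand side has integral $O(1/r')$ over the corresponding $\alpha$. Since $\{B_\infty\le B_0\}$ has measure $\les B_0/r'$, we get (iii).
\end{proof}

\subsection{The amplitude}
Set
\[
\kappa=\dot J/J,\qquad \Phi=\log(J/s),\qquad\eps=\dot\Phi=\kappa-1/s,\qquad A=e^{-\Phi/2}=(s/J)^{\frac12}.
\]
Then $\eps\ge0$, and the Riccati equation $\dot\kappa=k-\kappa^2$ can be written in the forms
\begin{equation}\label{eq:ric}
\dot\eps=k-2\eps/s-\eps^2,\qquad\partial_s(J^2\eps)=J^2(k+\eps^2).
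\end{equation}
We use the abbreviations
\[
D=\min(B^2,r'),\qquad\gamma=D/B^2,\qquad\Theta=1+\sigma/D,\qquad P=\tau+\log(2+r'/B^2),
\]
and $J_*=J(\min(s,s_+),\alpha)$. Note that $B\les D$ and $B^{-1}\les\gamma\le1$. When $B$ is large, Lemma~\ref{lem:rays} shows that along the ray
\begin{equation}\label{eq:weak}
\int_0^ss_1\,r(s_1)^{-3}\,ds_1\les r'/B^2 .
\end{equation}

\begin{lemma}\label{lem:size}
At points that are not falling,
\[
J\approx J_*\Theta,\qquad\eps\les B^{-2}\Theta^{-1},\qquad0\le\Phi\les\gamma P,\qquad A\les e^{-c\tau}.
\]
At falling points, $\kappa=\frac14+O(e^{-\sigma/4})$ and $J\approx J_*e^{\sigma/4}\approx J_*R$.
\end{lemma}

\begin{proof}
Let first $s\le s_+$. From $\dot\eps\le k-\eps^2$ we get $\eps\le\int_0^sk$ and $\eps\les1$. By Lemma~\ref{lem:rays} this gives $\eps\les B^{-2}$, and then $\Phi\les\tau/B\les\gamma\tau$. If $\tau$ is large, then $k\gtrsim1$ on $[s_-,s_+]$, so $J$ grows exponentially there. As $A$ is nonincreasing, $A\les e^{-c\tau}$ for all $s$.

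We claim that $\kappa(s_+)\approx1/D$. The upper bound follows from $\eps\les B^{-2}$ and $s_+\gtrsim r'$. Since $k\gtrsim B^{-3}$ on an interval of length $\gtrsim B$ ending at $s_+$, the Riccati equation gives $\kappa(s_+)\gtrsim B^{-2}$. For large $B$ we also have $\kappa(s_+)\ge1/s_+\gtrsim1/r'$. This proves the claim.

Now let $s>s_+$ and $x>0$, so that $k\approx(B+\sigma)^{-3}$. Convexity gives $J\gtrsim J_*\Theta$ and $J\le J_*+\sigma\dot J$. Inserting the latter into $\ddot J=kJ$ and using Gronwall's inequality, we get $\dot J\les J_*/D$. Hence $J\approx J_*\Theta$ and $\kappa\les(D\Theta)^{-1}$. If $B^2\les r'$, this is the stated bound on $\eps$, and
\[
\Phi(s)\le\Phi(s_+)+C+\log(1+s_+/D)\les P .
\]
If $B^2\gg r'$, then $s\approx r'\Theta$. By \eqref{eq:ric}, $\partial_s(s\eps+\Phi)\le sk$, so \eqref{eq:weak} gives $s\eps+\Phi\les\gamma$, as required.

At falling points $k=\frac1{16}+O(e^{-\sigma/2})$. The assertion then follows from the equation $\partial_s(\kappa-\frac14)+(\kappa+\frac14)(\kappa-\frac14)=k-\frac1{16}$.
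\end{proof}

The natural size of $\partial_\alpha$ is
\[
m=(r'+J_*)/B\gtrsim1 .
\]
Both $m$ and $P$ are nondecreasing along rays, and $J/R\les m$ by Lemma~\ref{lem:size}. Fix a small constant $c_0>0$. On $s\ge c_0r'$ we have $J_*\gtrsim r'$, and hence
\begin{equation}\label{eq:m}
m/J\les(B\Theta)^{-1},\qquad Rm/J\les D/B=\gamma B .
\end{equation}

\begin{definition}
Let $v>0$ be a function on $\{s\ge c_0r'\}$. We write $u\in\calS(v)$ if for all $i,j\ge0$ there is a constant $C$, independent of $r'$, such that
\[
|\partial_s^i\partial_\alpha^ju|\le CP^C\,v\,B^{-i}m^j\qquad\text{on }s\ge c_0r' .
\]
\end{definition}

\begin{lemma}\label{lem:symb}
One has $A\in\calS(A)$, $b,B\in\calS(B)$, $\kappa\in\calS(1/B)$, and
\[
q:=A^{-1}(\Delta_\Sigma-W)A\in\calS(\gamma B^{-2}\Theta^{-2}).
\]
Moreover, $J^{-1}\partial_\alpha$ maps $\calS(v)$ into $\calS(v/(B\Theta))$, and $\partial_\vp$ maps $\calS(v)$ into $\calS(\gamma Bv)$.
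\end{lemma}

\begin{proof}
The claims on $b$ and $B$ follow from their definitions. We first show by induction on $j\ge1$ that, at all points with $s>0$ that are not falling,
\begin{equation}\label{eq:ind}
|\partial_\alpha^jx|\les P^Cm^jB,\qquad|\partial_\alpha^j\eps|\les P^Cm^j\eps,\qquad|\partial_\alpha^j\Phi|\les P^Cm^j\Phi .
\end{equation}
Differentiate $\partial_\alpha x=-bse^{\Phi}/R(x)$ a further $j-1$ times. We have $|\partial_\alpha^ib|\les Bm^i$, $J/R\les m$, and $|\partial_x^i\log R|\les r^{-i}\les B^{-i}$ for $i\ge1$. So the first bound follows from the induction hypothesis. Since $|\partial_x^ik|\les kr^{-i}$, it implies $|\partial_\alpha^jk|\les P^Cm^jk$. By \eqref{eq:ric},
\begin{equation}\label{eq:ricj}
\partial_s(J^2\partial_\alpha^j\eps)=J^2\Big(\partial_\alpha^jk-\sum_{0<i<j}\binom ji\partial_\alpha^i\eps\,\partial_\alpha^{j-i}\eps\Big).
\end{equation}
The right-hand side is bounded by $P^Cm^jJ^2(k+\eps^2)=P^Cm^j\partial_s(J^2\eps)$. As $P$ and $m$ are nondecreasing, one integration gives the second bound in \eqref{eq:ind}, and another gives the third.

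At falling points all $x$-derivatives of $k$ and $W$ are $O(e^{-\sigma/2})$, and $J^2\approx J_*^2e^{\sigma/2}$. The same induction, with \eqref{eq:ricj} integrated from $s_+$, gives
\[
|\partial_\alpha^jx|+|\partial_\alpha^j\Phi|\les P^Cm^j,\qquad|\partial_\alpha^j\eps|\les P^Cm^je^{-\sigma/4}.
\]

Now let $s\ge c_0r'$, so that $1/s\le\kappa\les1/B$. The derivatives involving $s$ are obtained recursively from $\dot\Phi=\eps$, from \eqref{eq:ric}, and from
\[
\ddot x=(b/R)^2R_x/R,\qquad \partial_\alpha\dot x=-(bJ/R)(\kappa-\dot xR_x/R).
\]
These equations show that $\dot x\in\calS(1)$ and $\kappa\in\calS(1/B)$. They also show that $u\in\calS(u)$ whenever $u$ is a power of $r$, $R$, $J$ or $A$. At points that are not falling we have $r\gtrsim B\Theta$, and they give
\[
k,W\in\calS(B^{-3}\Theta^{-3}),\qquad\eps\in\calS(B^{-2}\Theta^{-1}),\qquad\Phi\in\calS(\gamma).
\]
At falling points they give $\kappa-\frac14,\ k-\frac1{16},\ W+\frac1{64}\in\calS(e^{-\sigma/4})$ and $\partial_\alpha\Phi\in\calS(m)$. The mapping properties now follow from \eqref{eq:frame} and \eqref{eq:m}.

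Finally, $\Delta_\Sigma=\partial_s^2+\kappa\partial_s+(J^{-1}\partial_\alpha)^2$, so that
\[
q=\frac{\kappa^2-s^{-2}}4-\frac k2-W+\frac14(J^{-1}\partial_\alpha\Phi)^2-\frac12(J^{-1}\partial_\alpha)^2\Phi .
\]
The last two terms lie in $\calS(\gamma B^{-2}\Theta^{-2})$ by \eqref{eq:m}. At points that are not falling the same holds for the others, because $\kappa^2-s^{-2}=\eps^2+2\eps/s$ and $1/s\les(D\Theta)^{-1}\les\gamma/\Theta$. At falling points the constants cancel, since $\frac1{64}-\frac1{32}+\frac1{64}=0$. What remains there lies in $\calS(e^{-\sigma/4}+s^{-2})\subset\calS(\Theta^{-2})$.
\end{proof}

The region $s\le2c_0r'$ is simpler. In the coordinates $((x-x')/r',\vp)$, the metric divided by $r'^2$ is uniformly smooth and uniformly positive there. Hence, in that region,
\begin{equation}\label{eq:near}
B\approx r',\quad|\vp|\le\pi/2,\quad|q|\les r'^{-2},\quad|\partial_\vp^jA|\les1,\quad|\partial_\vp^2s|\les r'^2/s .
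\end{equation}

\section{The parametrix and its error}\label{sec:par}

\noindent Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. With a large constant $C_2$, to be fixed in Lemma~\ref{lem:outer}, put
\[
B_*=C_2\sqrt{r'/\min(1,\lambda)},\qquad\chi_*=\chi_0(B/B_*).
\]
Choose $C_3$ so large that $r'\min(1,\lambda)\ge C_3$ implies $\chi_*=1$ on $s\le2c_0r'$. By Corollary~\ref{cor:high} we may assume from now on that
\[
\lambda r'\ge C_3 .
\]
If $r'<C_3$, which forces $\lambda>1$, we redefine $\chi_*=0$. Finally, let
\[
\chi=1\quad\text{if }\lambda\ge1,\qquad\chi=\chi_*\quad\text{if }\lambda<1 .
\]
Thus at low frequencies we discard the rays that pass close to the hole. On the support of $\chi$ we have $\gamma\les\lambda$, and therefore $\lambda B\gtrsim1$.

The Euclidean counterparts of $K_\mu^+$ and $K_\mu$ in the plane are
\[
E^+(t,s)=\frac i4\int e^{-i\omega t}\beta\Big(\frac\omega\lambda\Big)H_0^{(1)}(\omega s)\,d\omega,\qquad E(t,s)=\frac14\int e^{-i\omega t}\beta\Big(\frac\omega\lambda\Big)J_0(\omega s)\,d\omega ,
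\]
where $H_0^{(1)}$ and $J_0$ are the Hankel and Bessel functions. Their asymptotics and integration by parts give
\begin{equation}\label{eq:E+}
|\partial_s^jE^+|\les\lambda^{1+j}(\lambda s)^{-\frac12}\la\lambda(t-s)\ra^{-N}\qquad\text{if $\lambda s\gtrsim1$ or $j=0$},
\end{equation}
\begin{equation}\label{eq:E}
|\partial_s^jE|\les\lambda^{1+j}\la\lambda s\ra^{-\frac12}\la\lambda(t-s)\ra^{-N}\qquad\text{if }t\ge0 .
\end{equation}
For $j=1$ the bound \eqref{eq:E} holds with the extra factor $\min(1,\lambda s)$.

\begin{lemma}\label{lem:par}
Let $r\ge r'$, $L=C_1\lambda r'$, and let $w(\vp)$ be the value of $\chi AE(t,s)$ at the point $(x,\vp)\in\Sigma$. Then
\[
K(t,p,p')=\frac{\sqrt{RR_0}}{4\pi rr'}\,T_Lw(\theta)+O\big(\lambda\min(1/r,\Lambda/|t|)\big).
\]
\end{lemma}

\begin{proof}
Let $w^+=\chi AE^+$ and $\check\beta(t)=\int e^{-i\omega t}\beta(\omega/\lambda)\,d\omega$. We have $2\dot A+\eps A=0$, and $\chi A$ is smooth and equals $1$ at the source. Therefore
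\[
(\partial_t^2-\Delta_\Sigma+W)w^+=\check\beta(t)\,\delta_{(x',0)}+F,\qquad F=-\big[(\Delta_\Sigma-W)(\chi A)\big]E^+-2A\dot\chi\,\partial_sE^+ .
\]
For a function $u$ on $\Sigma$ write $u_\mu(x)=\sqrt{RR_0}\,\hat u(x,\mu)$. Parseval's identity for $\tilde u$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:pars}
\sum_\mu\mu^{2j}\|u_\mu\|_{L^2(\R)}^2\les r'\,\|\la\vp\ra\partial_\vp^ju\|_{L^2(\Sigma)}^2 .
\end{equation}
By \eqref{eq:Sigma}, $(\partial_t^2+H_\mu)w_\mu^+=\check\beta\,\delta_{x'}+F_\mu$. By \eqref{eq:E+}, \eqref{eq:pars} and Lemma~\ref{lem:rays}, $w_\mu^+$ and its time derivatives tend to zero rapidly in $L^2$ as $t\to-\infty$. So $w_\mu^+$ is the forward solution of this equation. The time frequencies of $F$ lie in the support of $\beta(\cdot/\lambda)$, and hence
\[
K_\mu^+(t,x,x')=w_\mu^+(t,x)-\calR_\mu(t,x),\qquad\calR_\mu(t)=\frac1{2\pi}\int\tilde K_\mu^+(t-t')F_\mu(t')\,dt' .
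\]
Here $\tilde K_\mu^+$ is defined with a cutoff $\tilde\beta$ equal to $1$ on ${\rm supp}\,\beta$. Insert this into \eqref{eq:K}. In view of Corollary~\ref{cor:high} and $|P_\ell|\le1$, it remains to prove that for all $t\in\R$
\begin{equation}\label{eq:rem}
\sum_{\mu\le2L}\mu|\calR_\mu(t,x)|\les\lambda r'\min(1,\Lambda r/|t|).
\end{equation}

By a smooth partition of unity in $s$, write $F=\sum_\rho F^\rho$ with $\rho=2^nc_0r'$, $n\ge0$. The first piece is supported in $s\le2c_0r'$ and the others in $\rho/2\le s\le2\rho$. We claim that
\begin{equation}\label{eq:source}
\sum_{\mu\le2L}\mu\int\la t/\rho\ra^2\|F_\mu^\rho(t)\|_2\,dt\les\lambda^{\frac32}r'\cdot\frac{r'}\rho .
\end{equation}
Assume this for the moment. Since $F_\mu^\rho$ is supported in $|y|\les\rho$ and $\mu/\lambda\les r'$, Lemma~\ref{lem:decay} applies on the scale $C(\rho+r)$. It bounds the left-hand side of \eqref{eq:rem} by
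\[
\lambda r'\sum_\rho\frac{r'}\rho\Big\la\frac t{\Lambda(\rho+r)}\Big\ra^{-2}\les\lambda r'\min(1,\Lambda r/|t|).
\]

We turn to \eqref{eq:source}. The area element is $J\,ds\,d\alpha$, and by \eqref{eq:E+}
\begin{equation}\label{eq:area}
A^2J\,|\lambda^{-j}\partial_s^jE^+|^2\les\lambda\la\lambda(t-s)\ra^{-2N}.
\end{equation}
For the first piece, \eqref{eq:near} gives $\|F^\rho(t)\|_{L^2(\Sigma)}\les r'^{-2}\la t/r'\ra^{-4}$. By Cauchy--Schwarz in $\mu$ and \eqref{eq:pars}, its contribution is $\les L^{3/2}r'^{1/2}r'^{-1}\approx\lambda^{3/2}r'$.

We split each of the other pieces by a smooth dyadic partition of unity in $B$. Let $F^{\rho,B_0}$ be the part on which $B\approx B_0$, and let $D_0,\gamma_0$ be the values of $D,\gamma$ for $B=B_0$. All cutoffs lie in $\calS(1)$, and $1+|s-x'|/D\les\tau\Theta$ by Lemma~\ref{lem:rays}. Hence Lemma~\ref{lem:symb} shows that
\[
F^{\rho,B_0}=A\big(a_0E^++a_1\lambda^{-1}\partial_sE^+\big),\qquad a_0,a_1\in\calS(v),
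\]
where
\[
v(s)=\gamma_0B_0^{-2}\big(1+|s-x'|/D_0\big)^{-2}.
\]
There is one exception. If $\lambda<1$ and $B_0\approx B_*$, then derivatives of $\chi$ occur. Since $\dot\chi$ is supported in $|s-x'|\les B_0$, they are accounted for by adding to $v$ the terms
\[
B_0^{-2}\big(1+|s-x'|/r'\big)^{-2}+\lambda B_0^{-1}\big(1+|s-x'|/B_0\big)^{-2}.
\]
In either case $v$ is essentially constant on intervals of length $1/\lambda$, and
\[
\int_{s\approx\rho}v\,ds\les e(B_0)\,r'/\rho ,
\]
where $e(B_0)=\gamma_0^2$ in general and $e(B_0)=\lambda$ in the exceptional case.

Since $\partial_\vp s=b\in\calS(B)$ and $\gamma\les\lambda$, Lemma~\ref{lem:symb} shows that each derivative $\partial_\vp$ of $F^{\rho,B_0}$ costs a factor $\lambda B_0$ and a power of $P$. We have $|\vp|\les\tau$, and we integrate the powers of $\tau$ in $\alpha$ by Lemma~\ref{lem:rays}(iii). Using \eqref{eq:area} on each $s$-interval of length $1/\lambda$ and summing over these intervals, we obtain for $j\le2$
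\[
\int\la t/\rho\ra^2\|\la\vp\ra\partial_\vp^jF^{\rho,B_0}(t)\|_{L^2(\Sigma)}\,dt\les(\lambda B_0)^j\Big(\frac{B_0}{r'}\Big)^{\frac12}\log^C\Big(2+\frac{r'}{B_0^2}\Big)\,e(B_0)\frac{r'}\rho .
\]
As $\lambda B_0\gtrsim1$, we have $\sum_\mu\mu^2(1+\mu/(\lambda B_0))^{-4}\les(\lambda B_0)^3$. By Cauchy--Schwarz and \eqref{eq:pars}, the piece $F^{\rho,B_0}$ thus contributes to \eqref{eq:source} at most a multiple of
\[
\lambda^{\frac32}B_0^2\,e(B_0)\log^C(2+r'/B_0^2)\;r'/\rho .
\]
Now $B_0^2\gamma_0^2=r'\min(B_0^2/r',\,r'/B_0^2)$ decays geometrically on both sides of $B_0=\sqrt{r'}$. For the $O(1)$ exceptional values, $B_0^2\lambda\approx r'$. Summing over $B_0$ proves \eqref{eq:source}.
\end{proof}

\section{The estimates of the main term}\label{sec:main}

\noindent By Lemma~\ref{lem:par}, the bound \eqref{eq:goal} is reduced to
\begin{equation}\label{eq:Tgoal}
\|T_Lw\|_\infty\les\lambda\Lambda\sqrt{rr'}/t,\qquad t\ge1/\lambda .
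\end{equation}
No point of the line $\{x\}\times\R_\vp$ is falling, and on this line $s\les r\tau$. Since $A\les e^{-c\tau}$ and $|\vp|\les\tau$, the even function $w$ is a Schwartz function. Write
\[
w=w_1+w_2,\qquad w_1=\chi_*AE .
\]
Then $w_2=0$ if $\lambda<1$. We begin with $w_1$, which collects the rays that do not focus.

\begin{lemma}\label{lem:outer}
If $C_2$ is large enough, then $\|T_Lw_1\|_\infty\les\lambda\sqrt{rr'}/t$.
\end{lemma}

\begin{proof}
We may assume that $r'\ge C_3$ and, by continuity, that $x>x'$. Each ray then meets our line at most once. So $\alpha$ is an increasing function of $\vp\ge0$, and so is $s$, because $\partial_\vp s=b$. The minimum of $r$ on the segment from the source to $(x,\vp)$ is nonincreasing in $\alpha$. By Lemma~\ref{lem:rays}(i) it follows that $B\approx B_\infty\gtrsim B_*$ on the smallest interval $[0,\vp_*]$ that contains the support of $\chi_*$ in $\vp\ge0$. On this interval $P\approx1$.

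Along a ray consider $Y=R_0R\sin\vp/b$. By \eqref{eq:ray}, $Y(0)=0$, $\dot Y(0)=1$, and
\[
\ddot Y=\big(k\dot x^2+b^2R^{-4}(R_x^2-1)\big)Y=O(r^{-3})Y
\]
as long as $r\ge r_0$. For the segments just considered, the integral in \eqref{eq:weak} is $O(C_2^{-2})$. If $C_2$ is large, Volterra iteration gives $s/2\le Y\le2s$ along them. In particular $\sin\vp$ does not return to zero, so $\vp_*<\pi$.

Use $s$ as the variable on $[0,\vp_*]$. Then
\[
-\frac{d\cos\vp}{ds}=\frac{\sin\vp}b=\frac Y{RR_0}\approx\frac s{rr'} ,
\]
and \eqref{eq:M2} becomes
\begin{equation}\label{eq:abel}
\|T_Lw_1\|_\infty\les\sqrt{rr'}\,\sup_{s_0>0}\int_{s>s_0}\frac{|b^{-1}\partial_\vp w_1|}{\sqrt{s^2-s_0^2}}\,ds .
\end{equation}

We claim that $a=\chi_*A$ satisfies $|b^{-1}\partial_\vp a|\les\lambda\min(1,\lambda s)$. Let $c>0$ be small.

\smallskip
\underline{Case 1:} $\alpha\ge c$ and $s\ge c_0r'$. Then $b\approx B$ and $\lambda s\gtrsim1$. Lemma~\ref{lem:symb} gives $|\partial_\vp a|\les\gamma B\les\lambda B$.

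\smallskip
\underline{Case 2:} $\alpha\le c$ or $s\le c_0r'$. These points form an interval starting at $\vp=0$, on which $B\approx r'$ and $\vp\le\pi/2$. By Lemma~\ref{lem:symb} and \eqref{eq:near}, $|\partial_\vp^2a|\les1$ there. As $a$ is even,
\[
|b^{-1}\partial_\vp a|\les\vp/b\approx s/(rr')\les\lambda\min(1,\lambda s).
\]

The claim and \eqref{eq:E} give
\[
s^{-\frac12}|b^{-1}\partial_\vp w_1|\les\lambda^{\frac52}\la\lambda s\ra^{-1}\la\lambda(t-s)\ra^{-3}\les\lambda^{\frac32}t^{-1}\la\lambda(t-s)\ra^{-2}.
\]
Now $s^2-s_0^2\ge s(s-s_0)$ and $\int_{s>s_0}(s-s_0)^{-1/2}\la\lambda(t-s)\ra^{-2}\,ds\les\lambda^{-1/2}$. So the integral in \eqref{eq:abel} is $\les\lambda/t$.
\end{proof}

The remaining rays pass within a constant multiple of the Einstein radius. They include all those that wind around the hole.

\begin{lemma}\label{lem:inner}
Let $\lambda\ge1$, and let $u=w$ or $u=w_2$. For $j\le2$,
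\begin{equation}\label{eq:wj}
|\partial_\vp^ju|\les\big(\lambda(B+\sqrt{r'})\big)^j\,e^{-c|\vp|}\,\frac{\sqrt{\lambda r}}t\,\la\lambda(t-s)\ra^{-2}.
\end{equation}
Consequently, $\|T_Lw_2\|_\infty\les\lambda^{3/2}\sqrt{rr'}/t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:symb}, \eqref{eq:near} and \eqref{eq:E}, each derivative costs a factor
\[
\lambda BP^C\les\lambda(B+\sqrt{r'})\tau^C .
\]
Since $\la\lambda s\ra\les\lambda r\tau$, we also have
\[
\lambda\la\lambda s\ra^{-\frac12}\la\lambda(t-s)\ra^{-1}\les\lambda\sqrt{\lambda r\tau}\,\la\lambda s\ra^{-1}\la\lambda(t-s)\ra^{-1}\les\sqrt{\lambda r\tau}/t .
\]
Finally, $\tau^CA\les e^{-c|\vp|}$ by Lemmas~\ref{lem:rays} and~\ref{lem:size}. This proves \eqref{eq:wj}. On the support of $w_2$ we have $B\les\sqrt{r'}$, so \eqref{eq:M1} gives the last assertion.
\end{proof}

These two lemmas prove \eqref{eq:Tgoal}, and hence \eqref{eq:goal} and \eqref{eq:dyadic}. The next lemma, applied with $\omega\beta(\omega)$ in place of $\beta(\omega)$, gives the lower bound in Theorem~\ref{thm2}.

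\begin{lemma}\label{lem:lower}
Let $\beta\ge0$, $\beta\not\equiv0$. For all large $t$ there is a point $p'$ with $r'\approx t$ such that $|K(t,-p',p')|\gtrsim\lambda^{3/2}/t$ for all $\lambda\ge\lambda_0$, where $\lambda_0$ does not depend on $t$.
\end{lemma}

\begin{proof}
Take $x=x'$ large, $\lambda\ge1$, and let $t$ be the distance in $\Sigma$ from $(x',0)$ to $(x',\pi)$. By Einstein's deflection formula, see \cite{SEF}, a complete ray with large impact parameter $b$ sweeps out the angle $\pi+4/b+O(b^{-2})$. We subtract the two parts in $r>r'$, using \eqref{eq:ray}. It follows that an incoming ray with $b\approx\sqrt{r'}$ returns to the radius $r'$ at
\[
\vp=\pi+4/b-2b/r'+O(1/r').
\]
As geodesics on $\Sigma$ are unique, $b\approx B\approx\sqrt{r'}$ on the interval $|\vp-\pi|\le r'^{-1/2}$. There $A\approx1$ by Lemma~\ref{lem:size}. Moreover $t\approx r'$, and by continuity $t$ takes all large values as $r'$ varies. The proof of Lemma~\ref{lem:outer} shows that $B\les\sqrt{r'}$ wherever $|\vp|\ge\pi$.

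The Bessel asymptotics and $\beta\ge0$ give $|\partial_sE(t,t)|\approx\lambda^{3/2}t^{-1/2}$. Hence, for large $\lambda$,
\[
|w'(\pi)|=\big|Ab\,\partial_sE(t,t)+O(\lambda^{\frac12})\big|\approx\lambda^{\frac32}.
\]
Since $w$ is even, $\tilde w'(\pi)=2\sum_{n\ge0}(-1)^nw'((2n+1)\pi)$. Rays that return have $\partial_\vp s=b>b_c$, so $s-t\gtrsim1$ for $n\ge1$. By \eqref{eq:wj} these terms add up to $O(\lambda^{-1/2})$. Thus $|\tilde w'(\pi)|\approx\lambda^{3/2}$.

By \eqref{eq:wj} again, $|\tilde w''|\les\lambda^{5/2}r'^{1/2}$ on $|\vp-\pi|\le r'^{-1/2}$, and $|\tilde w'|\les\lambda^{3/2}r'^{1/2}$ everywhere. The operator $\eta(i\partial_\vp/L)$ is convolution with a Schwartz function of integral $1$ on the scale $1/L\approx1/(\lambda r')$. So it changes $\tilde w'(\pi)$ by $O(\lambda^{3/2}r'^{-1/2})$, and \eqref{eq:M1} gives $|T_Lw(\pi)|\approx\lambda^{3/2}$. By Lemma~\ref{lem:par},
\[
|K(t,-p',p')|\ge(c\lambda^{\frac32}-C\lambda)/r' .\qedhere
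\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Choose $\beta$ with $\sum_{\lambda\in2^\Z}\beta(\cdot/\lambda)=1$ on $(0,\infty)$. Let $\zeta(r)$ be smooth, equal to $1$ on $r\ge r_0$ and supported in $r>r_1$, where $2<r_1<r_0$. Write $\psi_0=\sum_{j\ge0}\zeta g_j$, where the $g_j$ are the Euclidean Littlewood--Paley pieces of $\psi_0$. On $r\ge r_1$ the coefficients of $H$ are bounded with all their derivatives, so $\|H^2(\zeta g_j)\|_1\les2^{4j}\|g_j\|_1$. Apply \eqref{eq:dyadic} on $r\ge r_1$, once with $\beta$ and once with $\omega^{-4}\beta(\omega)$. This gives
\[
\sup_{r\ge r_0}\big|\cos(t\sqrt H)\beta(\sqrt H/\lambda)\zeta g_j\big|\les|t|^{-1}\lambda^2\Lambda\min\big(1,(2^j/\lambda)^4\big)\|g_j\|_1 .
\]
The sum over $\lambda$ is $\les|t|^{-1}2^{5j/2}\|g_j\|_1$. For $H^{-1/2}\sin(t\sqrt H)$ the factor $\lambda^2\Lambda$ is replaced by $\lambda\Lambda$, which leads to $2^{3j/2}$. This proves \eqref{eq:main}.

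For sharpness, fix $t$ and $p'$ as in Lemma~\ref{lem:lower}, take $\beta\ge0$, and let $\lambda\to\infty$. The kernel of $e^{-it\sqrt H}\beta(\sqrt H/\lambda)$ has size $\approx\lambda^{5/2}$ at $(-p',p')$. Its gradient in the second variable is $O(\lambda^{7/2})$ nearby, by \eqref{eq:dyadic} and interior elliptic estimates. Let $g\ge0$ be a standard bump function of integral $1$ and radius $\delta/\lambda$ centered at $p'$, with $\delta$ small and fixed. Then
\[
\big|e^{-it\sqrt H}\beta(\sqrt H/\lambda)g\big|(-p')\gtrsim\lambda^{\frac52},\qquad\|g\|_{B^\varsigma_{1,1}}\les\lambda^\varsigma\quad(\varsigma>0).
\]
The function $e^{-it\sqrt H}\beta(\sqrt H/\lambda)g$ is the convolution in time of $\cos(t\sqrt H)g$ with $\lambda\phi_0(\lambda t)$. It is also the convolution of $H^{-1/2}\sin(t\sqrt H)g$ with $\lambda^2\phi_1(\lambda t)$. Here $\phi_0,\phi_1$ are fixed Schwartz functions. Times of modulus less than $t/2$ contribute $O(\lambda^{-N})$ by Sobolev embedding. If \eqref{eq:main} held with an index $\varsigma>0$ for $\psi_0$, we would therefore get $\lambda^{5/2}\les\lambda^\varsigma$. If it held with the index $\varsigma$ for $\psi_1$, we would get $\lambda^{5/2}\les\lambda^{1+\varsigma}$. So neither index can be lowered.
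\end{proof}

\end{document}
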